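\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\contribution}[2]{\par\medskip\noindent\hspace{.2in}%
\begin{minipage}{0.93\textwidth}\textbf{Contribution #1:} #2\end{minipage}\par\medskip}

\title{Beyond the Optimal Fixed Price:\\ Dominant-Strategy Bilateral Trade without a Deficit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much of the optimal social welfare in bilateral trade can be guaranteed by a mechanism that is dominant strategy incentive compatible, individually rational, and never runs a deficit. Cai and Wu showed that the guarantee of fixed prices lies between $0.72$ and $0.7381$, and it is now known to equal $0.738024\ldots$. This constant is the limit when the seller must receive exactly what the buyer pays. It has also remained the best known guarantee when only deficits are ruled out.

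We show that the latter requirement allows strictly more. For all independent value distributions, an explicit mechanism obtains at least $0.77$ of the optimal welfare. It uses only the seller's distribution, and its guarantee holds for every value of the buyer. We also show that no such mechanism guarantees $0.798$, where the previous upper bound was $0.8883$. The optimal ratio is thus confined to an interval of length $0.028$, although we do not determine it exactly. Finally, we extend the guarantee to all bipartite matching markets, including double auctions. For these markets we also show that the optimal ratio under strong budget balance is exactly the bilateral constant $0.738024\ldots$.
\end{abstract}

\section{Introduction}

In bilateral trade, a seller holds one item and values it at $S\sim F_S$, and a buyer values it at $B\sim F_B$. The two values are private and independent. If the item changes hands with probability $x(S,B)$, the social welfare is $\E[S+(B-S)\,x(S,B)]$, to be compared with $\OPT=\E[\max(S,B)]$. By the theorem of Myerson and Satterthwaite~\cite{MS83}, a truthful and voluntary mechanism generally needs a subsidy to reach $\OPT$. We study the fraction of $\OPT$ that can be guaranteed without a subsidy by a \emph{dominant strategy incentive compatible} (DSIC) mechanism.

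Cai and Wu~\cite[Theorem~3.1]{CW23} gave a DSIC, individually rational, budget balanced mechanism with ratio $0.72$, together with an upper bound of $0.7381$. Jiang, Gao and Cai~\cite{JGC26} and Lin et al.~\cite{LSD26} have since closed this gap at
\[
\beta_*=0.738024\ldots .
\]
These are results about fixed prices. The upper bounds extend to other DSIC mechanisms through the characterization of Hagerty and Rogerson~\cite{HR87}, which requires \emph{strong} budget balance: the seller receives exactly what the buyer pays. The definition of budget balance stated in~\cite{CW23} asks only that there be no deficit. Under that definition the characterization fails~\cite{SW18,BNS26}. To our knowledge, the best bounds on the optimal ratio were then $\beta_*$ from below and $0.8883$ from above, the latter because it holds even for Bayesian mechanisms~\cite{LQW26a}.

\subsection{Our Contributions}

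Our main result is that fixed prices are not worst-case optimal among DSIC mechanisms without a deficit.

\contribution{1}{For any $F_S$, there is a DSIC mechanism that is individually rational and runs no deficit in every realization, and whose welfare is at least $0.77\cdot\OPT$ for every $F_B$. See Theorem~\ref{thm:main}.}

In particular, the upper bound $0.7381$ of~\cite{CW23} is specific to strong budget balance. Our mechanism is a lottery over the following \emph{two-tier mechanisms}. A fixed price is the special case $p=\tau$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Mechanism 1: The two-tier mechanism $\mathcal M(p,\tau,\beta)$, for $0\le p\le\tau<\beta$.}\\[2pt]
The seller reports $s$ and the buyer reports $b$.
\begin{enumerate}
\item If $p\le b<\beta$ and $s\le p$, trade at price $p$ with probability $\frac{\beta-\tau}{\beta-p}$.
\item If $b\ge\beta$ and $s\le\tau$, trade. The seller receives $\tau$. The buyer pays $\tau$ if $s\le p$, and $\beta$ otherwise.
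\item In all other cases there is no trade and no payment.
\end{enumerate}
\end{minipage}}
\end{center}

The hard instances for fixed prices combine an ordinary buyer, who needs a low price, with a rare buyer of huge value, for whom the seller should be offered a high price. When $\beta$ is large, Mechanism~1 serves both at the cost of a slightly smaller probability of trade in the lower tier. The work lies in handling buyer values at every scale. We do this with a price density that is cut off at a point $\tau$ and then upgraded to two-tier mechanisms. Indexed by the seller's quantile, the instances for which no cutoff works are feasible solutions of a simple program, whose value we bound by hand.

\contribution{2}{There is an explicit instance on which every DSIC, individually rational mechanism without a deficit obtains less than $0.798\cdot\OPT$. See Theorem~\ref{thm:main}.}

The gap for this class therefore shrinks from $[0.738,0.8883]$ to $[0.77,0.798]$. Finding the exact ratio remains open, and we do not claim that either endpoint is tight. Our last result removes the restriction to one buyer and one seller.

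\contribution{3}{The ratio $0.77$ is achievable in every bipartite matching market with independent values. Under strong budget balance, the optimal DSIC ratio over these markets is exactly $\beta_*$. See Theorem~\ref{thm:markets}.}

\subsection{Related Work}

\paragraph{Fixed-Price Mechanisms.} The guarantee $1-1/e$ of Blumrosen and Dobzinski~\cite{BD21} was raised in~\cite{KPV22,LRW23,CW23,GK26} before $\beta_*$ was identified~\cite{JGC26,LSD26}. Two ideas from this line are used here. Liu, Ren and Wang~\cite{LRW23} build from the buyer's distribution a price density that meets the target exactly for each seller value; our density is its seller-side counterpart. Lin et al.~\cite{LSD26} certify $\beta_*$ by a change of variables that exposes a hidden convexity. We follow that strategy with different variables and additional constraints.

\paragraph{Mechanisms with a Budget Surplus.} Schwartz and Wen~\cite{SW18} showed that a budget surplus together with partial trade can outperform every posted price. Babaioff, Nisan and Shaulker~\cite{BNS26} proved that for independent values the advantage in the traders' surplus can be unbounded, that it requires randomization, and that a constant fraction of the optimal gains from trade is still out of reach. Mechanism~1 is a version of the two-profile building block described in~\cite{BNS26}. Those separations concern particular instances, whereas we prove a guarantee for all instances. We use the welfare objective of~\cite{CW23}, in which payments are transfers. We make no claim about the other objective studied in~\cite{BNS26}, which subtracts the money kept by the mechanism.

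\paragraph{Bayesian Mechanisms and Larger Markets.} Dobzinski and Shaulker~\cite{DS26} obtain $0.746$ by letting the buyer make an offer subject to a reserve; see also~\cite{Bel26}. That mechanism is not DSIC for the buyer. Liu, Qin and Wang~\cite{LQW26a} determine the optimal Bayesian ratio $0.88825\ldots$ and transfer it to matching markets, building on~\cite{LQW26b}. Section~\ref{sec:markets} adapts their idea of conditioning on rectangles of values to dominant strategies. Earlier DSIC, strongly budget balanced double auctions achieve $1/16$~\cite{CKLT16} and $1/2$~\cite{BK21} of the optimal welfare.

\section{Preliminaries}

\paragraph{Bilateral Trade.} The values $S$ and $B$ are independent and nonnegative, with finite means. On reports $(s,b)$, a mechanism randomly determines whether trade occurs, what the buyer pays, and what the seller receives. We write $x(s,b)$ for the probability of trade.

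\paragraph{Admissible Mechanisms.} A mechanism is DSIC if, whatever the other agent reports, truthful reporting maximizes each agent's expected utility over the mechanism's coins. We call it \emph{admissible} if, in addition, in every realization no truthful agent is worse off than without trade and the buyer pays at least what the seller receives. A lottery over admissible mechanisms, drawn independently of the reports, is admissible.

\paragraph{Welfare and Gain.} Let $F$ be the seller's c.d.f., and define
\[
A(b)=\E[(b-S)^+]=\int_0^bF(t)\,dt,\qquad
\ell_p(b)=\E\big[(b-S)\ind[S\le p]\big]=A(p)+(b-p)F(p).
\]
The \emph{gain} of a mechanism at $b$ is $\E[(b-S)\,x(S,b)]$. Given $B=b$, the mechanism's welfare is $\E[S]$ plus its gain, and the optimal welfare is $\E[S]+A(b)$. The fixed price $p$ has gain $\ell_p(b)\ind[b\ge p]$.

\paragraph{Normalized Distributions.} Throughout, $r=0.77$. We call $F$ \emph{normalized} if its mean is at most $3.35$ and it has a continuous density that is positive wherever $F>0$. For such $F$ we seek a gain of at least $r(A(b)-1)$ at every $b$. Since $3.35>r/(1-r)$, scaling and smoothing will reduce the general case to this one.

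\section{A Near-Optimal Mechanism without a Deficit}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $F_S$ there is an admissible mechanism, depending only on $F_S$, such that
\[
\E\big[S+(b-S)\,x(S,b)\big]\ \ge\ 0.77\cdot\E[\max(S,b)]\qquad\text{for all } b\ge0 .
\]
In particular, it obtains at least $0.77\cdot\OPT$ for every $F_B$. Moreover, there is an instance on which every admissible mechanism obtains less than $0.798\cdot\OPT$.
\end{theorem}

We first give a condition on a cutoff $\tau$ under which the mechanism can be constructed. We then show that some cutoff satisfies it, and finally describe the hard instance.

\subsection{Constructing the Mechanism}

\begin{lemma}\label{lem:twotier}
Every two-tier mechanism $\mathcal M(p,\tau,\beta)$ is admissible.
\end{lemma}

\begin{proof}
Given the buyer's report, the seller faces no offer, an offer of $p$ with a fixed probability, or an offer of $\tau$. So she is truthful. If $s>\tau$ the buyer cannot trade, and if $p<s\le\tau$ he faces the price $\beta$. If $s\le p$, he chooses among the utilities $0$, $\frac{\beta-\tau}{\beta-p}(b-p)$ and $b-\tau$. The first is best for $b\le p$, the second for $p\le b\le\beta$, and the third for $b\ge\beta$, as the mechanism prescribes. The other two requirements are immediate.
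\end{proof}

Fix a normalized $F$ and let $b_0$ solve $A(b_0)=1$. For $b\ge b_0$ define
\[
Y(b)=\frac1{A(b)}\int_{b_0}^bF(t)^2\,dt,\qquad
\varphi(b)=\frac{F(b)-Y(b)}{A(b)},\qquad
\Phi(b)=\int_{b_0}^b\varphi(p)\,dp .
\]
Since $Y\le F\cdot(A-1)/A$, we have $\varphi>0$. Fixed prices weighted by $\varphi$ have total gain exactly $A(b)-1$, and their average is not too low.

\begin{lemma}\label{lem:density}
For every $\tau>b_0$ we have $\int_{b_0}^\tau\varphi F=Y(\tau)$, and
\begin{equation}\label{eq:base}
\int_{b_0}^{\min(b,\tau)}\varphi(p)\,\ell_p(b)\,dp=
\begin{cases}A(b)-1,& b_0\le b\le\tau,\\ A(\tau)-1+Y(\tau)(b-\tau),& b\ge\tau.\end{cases}
\end{equation}
Furthermore,
\begin{equation}\label{eq:meanprice}
\int_{b_0}^\tau(\tau-p)\,\varphi(p)\,dp\le\Phi(\tau)A(\tau).
\end{equation}
\end{lemma}

Suppose we use only the prices up to $\tau$. Beyond $\tau$ the gain in~\eqref{eq:base} has slope $Y(\tau)$, while $A$ may have slope up to $1$. Supplying the missing slope with the fixed price $\tau$ takes weight $(1-Y(\tau))/F(\tau)$. Upgrading the existing prices to two-tier mechanisms replaces the denominator $F(\tau)$ by a quantity $N$ that can exceed $1$.

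\begin{lemma}\label{lem:complete}
Let $\tau>b_0$ satisfy $v:=F(\tau)\ge r$. Write $\Phi=\Phi(\tau)$ and $Y=Y(\tau)$, and let
\[
N=\max\Big\{v,\ \frac e3\Big(v+\sqrt{v-Y/\Phi}\Big)\Big\}.
\]
If
\begin{equation}\label{eq:good}
\Phi+\frac{1-Y}{N}\le\frac1r ,
\end{equation}
then some lottery over two-tier mechanisms has gain at least $r(A(b)-1)$ at every $b\ge0$.
\end{lemma}

Lemmas~\ref{lem:density} and~\ref{lem:complete} are proved in Appendices~\ref{app:density} and~\ref{app:complete}. The second proof gives the lottery explicitly.

\subsection{A Factor Revealing Program for the Seller's Mean}

We show that if~\eqref{eq:good} fails at every cutoff with $F(\tau)\ge0.8$, then the seller's mean exceeds $3.35$. We use the quantile $v=F(\tau)$ as the independent variable and the ratio $\eta=Y/F$ as the unknown. Let $\gamma$ be the function that is linear on $[0.8,0.9]$ and on $[0.9,1]$, with
\[
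\gamma(0.8)=1.58,\qquad\gamma(0.9)=1.775,\qquad\gamma(1)=1.865 .
\]
In the following program, $v_0$ ranges over $(0,0.8)$ and $\eta$ over continuous functions $[v_0,1)\to[0,1)$. Values at $v=1$ are limits from the left.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\begin{center}The Optimization Problem $\mathsf{MeanOp}$\end{center}\v\begin{align}
\inf_{v_0,\eta}\quad& D(1)-\frac1{v_0}+2\int_{v_0}^1\frac{D(v)}{v^2}\,dv\nonumber\\
\textsf{s.t.}\quad& I(v)=\int_{v_0}^v\eta(t)\,\frac{dt}{t},\qquad
\ln D(v)=\int_{v_0}^v\frac{\eta(t)}{1-\eta(t)}\,\frac{dt}{t}\nonumber\\
&3I(v)+(3-2v)\,\eta(v)\ge\gamma(v)\qquad\forall v\in[0.8,1)\label{eq:constraint}
\end{align}
\end{minipage}}
\end{center}

\begin{lemma}\label{lem:reduce}
Let $F$ be normalized. If~\eqref{eq:good} fails for all $\tau>b_0$ with $F(\tau)\ge0.8$, then $\mathsf{MeanOp}$ has a feasible solution of value at most $\E[S]$.
\end{lemma}

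For fixed $v_0$, constraint~\eqref{eq:constraint} is linear in $\eta$ and the objective is convex in $\eta$. A few tangent inequalities therefore suffice to bound the program.

\begin{lemma}\label{lem:value}
Every feasible solution of $\mathsf{MeanOp}$ has value greater than $3.36$.
\end{lemma}

The proofs are in Appendices~\ref{app:reduce} and~\ref{app:value}.

\subsection{Hardness Result}

Our hard seller has an atom at zero. When she reports zero, she must be paid the information rent created by all trades with higher seller types. The buyer's payment at that same profile has to cover this rent. We use only this family of budget constraints.

\begin{lemma}\label{lem:hard}
Let $S$ be $0$ with probability $3/7$ and uniform on $[0,1]$ otherwise. Let $B\ge0.15$ satisfy
\[
\Pr[B\ge b]=0.6\,w(b)^2+0.4\,w(b)^3\quad\text{for } b\ge0.15,\qquad\text{where } w(b)=\frac{0.75}{b+0.6}.
\]
Every admissible mechanism has welfare less than $0.798\cdot\OPT$ on this instance. This holds even if individual rationality and no deficit are required only in expectation over the mechanism's coins.
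\end{lemma}

The proof is in Appendix~\ref{app:hard}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Lemma~\ref{lem:hard}. For the lower bound, if $\E[S]=0$ then the price $0$ is efficient. Otherwise, choose the unit of money so that $\E[S]=3.349$. Let $S'=S+\xi$, where $\xi$ is an independent Gamma variable of shape $2$ and mean $0.0003$. The distribution of $S'$ is normalized. By Lemmas~\ref{lem:reduce} and~\ref{lem:value}, it has a cutoff of quantile at least $0.8>r$ that satisfies~\eqref{eq:good}. Let $x$ be the allocation rule of the lottery given by Lemma~\ref{lem:complete} for $S'$. This lottery is admissible by Lemma~\ref{lem:twotier}.

The function $s\mapsto(b-s)\,x(s,b)$ is nonincreasing, because $x$ is nonincreasing in $s$ and vanishes for $s>b$. As $S\le S'$,
\[
\E[(b-S)\,x(S,b)]\ \ge\ r\big(\E[(b-S')^+]-1\big)\ \ge\ r\,\E[(b-S)^+]-1.0003\,r .
\]
Finally, $1.0003\,r=0.770231<0.77027=(1-r)\E[S]$. Adding $\E[S]$ to both sides proves the theorem.
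\end{proof}

If $F_B$ is also known, averaging shows that a single two-tier mechanism obtains $0.77\cdot\OPT$.

\section{Matching Markets}\label{sec:markets}

A \emph{matching market} is a finite bipartite graph between buyers and sellers. Seller $j$ owns one item and values it at $S_j$. Buyer $i$ wants one item from any neighbor and values it at $B_i$. All values are independent and nonnegative, with finite means. Any matching may trade, so a double auction is the case of the complete bipartite graph. The optimal welfare is
\[
\OPT=\sum_j\E[S_j]+\E\Big[\max_{\text{matchings } M}\ \sum_{ij\in M}(B_i-S_j)\Big].
\]

We use the following bilateral facts. For all independent values, some fixed price $p$, trading when $S\le p\le B$, obtains at least $\beta_*\cdot\OPT$~\cite{JGC26,LSD26}. No DSIC mechanism that is individually rational and strongly budget balanced in every realization guarantees more~\cite{LSD26}.

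\begin{theorem}\label{thm:markets}
Every matching market has
\begin{enumerate}
\item[(i)] a DSIC mechanism, individually rational and without a deficit in every realization, with welfare at least $0.77\cdot\OPT$; and
\item[(ii)] a deterministic DSIC, individually rational, strongly budget balanced mechanism with welfare at least $\beta_*\cdot\OPT$.
\end{enumerate}
\end{theorem}

Bilateral trade is a matching market, so the constant in (ii) is optimal and the constant in (i) cannot be raised to $0.798$. The idea is to give each agent one candidate partner, whom the agent's own report cannot change, and to run a bilateral mechanism on each mutual pair. The proof is in Appendix~\ref{app:markets}.

\begin{thebibliography}{99}
\small
\bibitem{BNS26} M.~Babaioff, N.~Nisan, and A.~Shaulker. The power and limits of money burning in bilateral trade. arXiv:2611.05505, 2026.
\bibitem{Bel26} S.~Bellam. Improved welfare bounds for buyer-offering with a reserve in bilateral trade. arXiv:2612.03036, 2026.
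\bibitem{BD21} L.~Blumrosen and S.~Dobzinski. (Almost) efficient mechanisms for bilateral trading. \emph{Games and Economic Behavior}, 130:369--383, 2021.
\bibitem{BK21} A.~Braun and T.~Kesselheim. Truthful mechanisms for two-sided markets via prophet inequalities. In \emph{EC}, 2021.
\bibitem{CW23} Y.~Cai and J.~Wu. On the optimal fixed-price mechanism in bilateral trade. In \emph{STOC}, 2023. arXiv:2301.05167.
\bibitem{CKLT16} R.~Colini-Baldeschi, B.~de Keijzer, S.~Leonardi, and S.~Turchetta. Approximately efficient double auctions with strong budget balance. In \emph{SODA}, 2016.
\bibitem{DS26} S.~Dobzinski and A.~Shaulker. Welfare maximization in bilateral trade: improved approximation guarantees beyond the fixed price barrier. arXiv:2606.04890, 2026.
\bibitem{GK26} G.~Giambartolomei and B.~de Keijzer. On the approximation ratio of optimal fixed-price mechanisms for single and multi-unit bilateral trade. In \emph{AAAI}, pages 16946--16953, 2026.
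\bibitem{HR87} K.~M. Hagerty and W.~P. Rogerson. Robust trading mechanisms. \emph{Journal of Economic Theory}, 42(1):94--107, 1987.
\bibitem{JGC26} T.~Jiang, M.~Gao, and S.~Cai. The exact approximation ratio of the optimal fixed-price mechanism in bilateral trade. Preprint, 2026.
\bibitem{KPV22} Z.~Y. Kang, F.~Pernice, and J.~Vondr\'ak. Fixed-price approximations in bilateral trade. In \emph{SODA}, pages 2964--2985, 2022.
\bibitem{LSD26} T.~Lin, Y.~Shi, K.~Dong, J.~Li, S.~Yu, and H.~Zhang. The exact welfare guarantee of fixed-price bilateral trade. arXiv:2609.35888, 2026.
\bibitem{LQW26b} Z.~Liu, Y.~Qin, and Z.~Wang. From bilateral trade to matching markets: sharp gains from trade. arXiv:2609.30702, 2026.
\bibitem{LQW26a} Z.~Liu, Y.~Qin, and Z.~Wang. Sharp second-best welfare in bilateral and matching markets. arXiv:2609.37366, 2026.
\bibitem{LRW23} Z.~Liu, Z.~Ren, and Z.~Wang. Improved approximation ratios of fixed-price mechanisms in bilateral trades. In \emph{STOC}, pages 751--760, 2023.
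\bibitem{Mye81} R.~B. Myerson. Optimal auction design. \emph{Mathematics of Operations Research}, 6(1):58--73, 1981.
\bibitem{MS83} R.~B. Myerson and M.~A. Satterthwaite. Efficient mechanisms for bilateral trading. \emph{Journal of Economic Theory}, 29(2):265--281, 1983.
\bibitem{San91} J.~S\'andor. A note on some inequalities for means. \emph{Archiv der Mathematik}, 56:471--473, 1991.
\bibitem{SW18} J.~A. Schwartz and Q.~Wen. Robust trading mechanisms with budget surplus and partial trade. \emph{Economic Theory Bulletin}, 6(2):201--208, 2018.
\end{thebibliography}

\appendix
\section{Missing Proofs in Section~\ref{sec:main}}

\subsection{Proof of Lemma~\ref{lem:density}}\label{app:density}

Differentiating $AY=\int_{b_0}^bF^2$ gives $Y'=F(F-Y)/A=\varphi F$. Since $Y(b_0)=0$, the first claim follows. The left side of~\eqref{eq:base} vanishes at $b_0$. Its derivative is $\varphi(b)A(b)+Y(b)=F(b)$ for $b<\tau$ and $Y(\tau)$ for $b>\tau$. This proves~\eqref{eq:base}.

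For~\eqref{eq:meanprice}, put $\eta=Y/F\in[0,1)$ and $D=A(1-\eta)$. Then $FD=AF-\int_{b_0}^bF^2$, so
\begin{equation}\label{eq:D}
(FD)'=AF',\qquad D'=(A-D)F'/F\ge0 .
\end{equation}
Let $T=A(\tau)$. In the variable $a=A(p)\in[1,T]$, the measure $\varphi(p)\,dp$ becomes $D\,da/a^2$. As $D$ is nondecreasing, the mean of $a$ under this measure is at least its mean under $da/a^2$, which is $T\ln T/(T-1)$. Convexity of $A$ and $A(0)=0$ give $p\ge a\tau/T$. Hence the mean price is at least $\tau\ln T/(T-1)$.

Inequality~\eqref{eq:meanprice} says that the mean price is at least $\mu:=\tau-T=\E[\min(S,\tau)]\le3.35$. It thus suffices to show that
\[
h(T):=\ln T-\frac{\mu(T-1)}{T+\mu}\ge0\qquad\text{for } T\ge1 .
\]
The fraction increases with $\mu$, so take $\mu=3.35$. Then $h(1)=0$ and
\[
h'(T)=\frac{T^2-7.8725\,T+11.2225}{T(T+3.35)^2}.
\]
The only local minimum of $h$ in $(1,\infty)$ is the larger root $T^*\in(6,6.01)$ of the numerator. We have $h(6)=\ln6-\frac{16.75}{9.35}>3\cdot10^{-4}$ and $|h'|<10^{-4}$ on $[6,T^*]$. So $h(T^*)>0$. \qed

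\subsection{Proof of Lemma~\ref{lem:complete}}\label{app:complete}

We need an elementary inequality. For $c>1$ it is a form of S\'andor's bound on the identric mean~\cite{San91}.

\begin{lemma}\label{lem:J}
For $c>0$, we have $J(c):=\int_0^\infty\frac{c\,dt}{1+2ct+t^2}\ge1+\ln\frac{1+2c}3$.
\end{lemma}

\begin{proof}
Call the right side $h(c)$. We have $J(1)=h(1)=1$. For $\theta>0$, $J(\cos\theta)=\theta/\tan\theta$ and $J(\cosh\theta)=\theta/\tanh\theta$. The functions $\theta-h(\cos\theta)\tan\theta$ and $\theta-h(\cosh\theta)\tanh\theta$ vanish at $0$. Both have derivative $\Delta(c)/c^2$, where $c$ is $\cos\theta$ or $\cosh\theta$ and
\[
\Delta(c)=\frac{c(2+c)}{1+2c}-h(c).
\]
Since $\Delta(1)=0$ and $\Delta'(c)=2c(c-1)/(1+2c)^2$, we have $\Delta\ge0$. So both functions are nonnegative.
\end{proof}

We assign weights of total $1/r$ to two-tier mechanisms so that the weighted gain is at least $A(b)-1$ for all $b$. Multiplying the weights by $r$ gives the lottery. Let
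\[
T=A(\tau),\qquad u=\int_{b_0}^\tau(\tau-p)\varphi(p)\,dp,\qquad
k=\frac1u\int_{b_0}^\tau(v-F(p))\varphi(p)\,dp=\frac{v\Phi-Y}u>0 .
\]
By~\eqref{eq:meanprice}, $Tk\ge v-Y/\Phi$.

\paragraph{The upper tier.} For $y\ge0$ define
\[
Q(y)=T+vy+ky^2,\qquad W(y)=\exp\int_0^y\frac{kt}{Q(t)}\,dt,\qquad a(y)=(1-Y)\frac{yW(y)}{Q(y)} .
\]
Then $a(0)=0$ and $a'=(1-Y)TW/Q^2>0$. Let $\Theta(y)=\int_0^yt\,a'(t)\,dt$. Since $a=(1-Y)W'/k$, integration by parts gives $\Theta=ya-(1-Y)(W-1)/k$. Therefore
\begin{equation}\label{eq:ode}
a(y)(T+vy)+ky\,\Theta(y)=(1-Y)\,y .
\end{equation}
Dividing by $y$ shows that $a(\infty)\le(1-Y)/v$. We also have $W(y)=\sqrt{Q(y)/T}\,\exp\big(-\frac v2\int_0^ydt/Q(t)\big)$. With $c=v/(2\sqrt{Tk})$, Lemma~\ref{lem:J} gives
\[
\frac{1-Y}{a(\infty)}=\sqrt{Tk}\;e^{J(c)}\ge\frac e3\big(v+\sqrt{Tk}\big).
\]
Together these bounds give $a(\infty)\le(1-Y)/N$.

\paragraph{The weights.} Let $y^*$ solve $\Theta(y^*)=u$, with $y^*=\infty$ if there is no solution. For $p\in[b_0,\tau]$ and $t\in(0,y^*)$, give
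\begin{itemize}
\item weight $\big(1-\Theta(y^*)/u\big)\,\varphi(p)\,dp$ to the fixed price $p$;
\item weight $\big(1+\frac{\tau-p}t\big)\,\varphi(p)\,dp\;d\Theta(t)/u$ to $\mathcal M(p,\tau,\tau+t)$.
\end{itemize}
As $d\Theta(t)/t=da(t)$, these weights sum to $\Phi+a(y^*)$, which is at most $1/r$ by~\eqref{eq:good}. Put the remaining weight on the fixed price $\tau$, whose gain is nonnegative.

\paragraph{The gain.} The gain of $\mathcal M(p,\tau,\tau+t)$ at $b$, multiplied by $1+\frac{\tau-p}t$, equals
\[
\ell_p(b)\,\ind[b\ge p]+\Big(\ell_\tau(b)-\ell_p(b)+\frac{\tau-p}t\,\ell_\tau(b)\Big)\ind[b\ge\tau+t].
\]
The first terms and the fixed prices $p$ together contribute~\eqref{eq:base}. This settles $b_0\le b\le\tau$, and for $b<b_0$ the target is negative.

For $b=\tau+y$ with $y\ge0$, the target is at most $T-1+y$. Also $\ell_\tau(b)=T+vy$ and $\ell_\tau(b)-\ell_p(b)\ge(v-F(p))\,y$. If $y\le y^*$, the weighted gain is therefore at least
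\[
T-1+Yy+ky\,\Theta(y)+a(y)(T+vy)=T-1+y
\]
by~\eqref{eq:ode}. If $y^*$ is finite and $y\ge y^*$, every mechanism in use trades exactly when $S\le\tau$. The weighted gain is then $(T+vy)/r$. It is at least $T-1+y$ at $y=y^*$ and has slope $v/r\ge1$, so the inequality persists. \qed

\subsection{Proof of Lemma~\ref{lem:reduce}}\label{app:reduce}

\paragraph{A linear consequence of failure.} We first show that if~\eqref{eq:good} fails at $\tau$ and $v=F(\tau)\ge0.8$, then
\begin{equation}\label{eq:linear}
3\Phi-2Y\ge\gamma(v).
\end{equation}
If $\Phi\ge1/r$, then $3\Phi-2Y\ge3/r-2>1.89$ and we are done. Suppose $\Phi<1/r$, and put $\bar v=Y/\Phi$. Failure means $(1/r-\Phi)N<1-\bar v\Phi$. Since $N\ge v>r$, this forces $\bar v<r$.

For $q\in[0.8,1]$ let $n(q)=\frac{77}{85}\big(q+\sqrt{q-\bar v}\big)$. Then $n(q)>0.88>\bar v$. Also $n(v)\le N$, because $77/85<e/3$. Replacing $N$ by $n(v)$ and solving for $\Phi$ gives $3\Phi-2Y>\Gamma(v)$, where
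\[
\Gamma(q)=(3-2\bar v)\,\frac{n(q)/r-1}{n(q)-\bar v}=(3-2\bar v)\Big(\frac1r-\frac{1-\bar v/r}{n(q)-\bar v}\Big).
\]
As $n$ is concave and $\bar v<r$, the function $\Gamma$ is concave. So it suffices to check $\Gamma(q)\ge\gamma(q)$ for $q\in\{0.8,0.9,1\}$. With $t=\sqrt{q-\bar v}$, this inequality reads
\[
5(3-2q+2t^2)(20t+20q-17)-\gamma(q)(85t^2+77t-8q)\ge0 .
\]
For the three values of $q$, the left side equals
\begin{align*}
q=0.8:&\quad200t(t-0.4)^2+15.7\,t^2-13.66\,t+3.112,\\
q=0.9:&\quad200t(t-0.52)^2+67.125\,t^2-70.755\,t+18.78,\\
q=1:&\quad200t(t-0.55)^2+91.475\,t^2-104.105\,t+29.92 .
\end{align*}
In each line the last three terms form a quadratic with negative discriminant. This proves~\eqref{eq:linear}.

\paragraph{Feasibility.} Let $v_0=F(b_0)>0$. As $\tau\downarrow b_0$, the left side of~\eqref{eq:linear} tends to $0$, so $v_0<0.8$. Regard $A$, $Y$, $\Phi$, $\eta=Y/F$ and $D=A(1-\eta)$ as functions of $v=F(b)\in[v_0,1)$. We have $d\Phi=dY/v=d\eta+\eta\,dv/v$, so $\Phi=\eta+I$. Thus~\eqref{eq:linear} is exactly~\eqref{eq:constraint}. By~\eqref{eq:D},
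\[
\frac{d(vD)}{dv}=A,\qquad v\,\frac{dD}{dv}=A-D=\frac{\eta}{1-\eta}\,D .
\]
Since $D(v_0)=1$, this $D$ is the one in $\mathsf{MeanOp}$.

\paragraph{The objective.} We have $\int_0^{b_0}(1-F)=b_0-1\ge1/v_0-1$, because $1=A(b_0)\le b_0v_0$. For $v_1\in(v_0,1)$, two integrations by parts give
\[
\E[S]\ \ge\ \frac1{v_0}-1+\int_{v_0}^{v_1}\Big(\frac1v-1\Big)dA
\ \ge\ \int_{v_0}^{v_1}\frac A{v^2}\,dv
=\frac{D(v_1)}{v_1}-\frac1{v_0}+2\int_{v_0}^{v_1}\frac D{v^2}\,dv .
\]
Letting $v_1\to1$ completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:value}}\label{app:value}

We may assume that the value is finite. Substitute $z=\ln(1/v)$, and let $z_0=\ln(1/v_0)$ and $z_1=\ln(5/4)<z_0$. Writing $D_1$ for the value of $D$ at $v=1$, the objective is
\[
V=D_1-1+\int_0^{z_0}(2D-1)e^z\,dz,\qquad\text{where}\quad\ln D=\int_z^{z_0}\frac\eta{1-\eta}\,dz' .
\]
Our certificate consists of the functions
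\[
\Lambda=\begin{cases}98/3,&z\le z_1,\\14,&z>z_1,\end{cases}\qquad
\Pi=\tfrac52+4\min(z,\ln2),\qquad
\omega=\begin{cases}4(1+z-\ln2)-e^z,&z\le\ln2,\\e^z,&z>\ln2 .\end{cases}
\]

\paragraph{The constraints.} The derivative of $vI/(3-2v)$ is $\big(3I+(3-2v)\eta\big)/(3-2v)^2$. Integrating~\eqref{eq:constraint} therefore gives
\[
I(1)-\tfrac47I(0.8)\ \ge\ \int_{0.8}^1\frac{\gamma(v)\,dv}{(3-2v)^2}
=\frac{1.865}2-\frac{1.58}{2.8}-\frac{1.95}4\ln\frac76-\frac{0.9}4\ln\frac65>0.252 .
\]
Multiplying by $98/3$ yields
\begin{equation}\label{eq:agg}
\int_0^{z_0}\Lambda\eta\,dz>8.232 .
\end{equation}

\paragraph{The objective.} We use $X\ge c\,(1+\ln(X/c))$ with $(X,c)=(D_1,5/2)$, and for $z\le\ln2$ with $(X,c)=(2De^z,4)$. For $z>\ln2$ we use $D\ge1$. After exchanging the order of integration,
\[
V\ \ge\ \tfrac52\big(1-\ln\tfrac52\big)-1+\int_0^{z_0}\Big(\omega+\Pi\,\frac\eta{1-\eta}\Big)dz .
\]
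The constant term exceeds $-0.7908$. By the AM--GM inequality,
\[
\Pi\,\frac\eta{1-\eta}-\Lambda\eta=\frac\Pi{1-\eta}+\Lambda(1-\eta)-\Pi-\Lambda\ \ge\ -\big(\sqrt\Lambda-\sqrt\Pi\big)^2 .
\]
Combining this with~\eqref{eq:agg},
\[
V>7.4412+\int_0^{z_0}\chi\,dz,\qquad\text{where}\quad\chi=\omega-\big(\sqrt\Lambda-\sqrt\Pi\big)^2 .
\]

\paragraph{The endpoint $z_0$.} The function $(\sqrt\Lambda-\sqrt\Pi)^2$ is nonincreasing and equals $2.0893\ldots$ for $z\ge\ln2$. On $[0,\ln2]$ we have $\omega\le e^z\le2$, so $\chi<0$ there. For $z\ge\ln2$ we have $\chi\ge2(z-\ln2)-0.09$. Hence, for every $z_0$,
\[
\int_0^{z_0}\chi\,dz\ \ge\ \int_0^{\ln2}\chi\,dz-\frac{0.09^2}4 .
\]
Next, $\int_0^{\ln2}\omega\,dz=4\ln2-2(\ln2)^2-1>0.8116$. On an interval where $\Lambda$ is constant and $z\le\ln2$, an antiderivative of $(\sqrt\Lambda-\sqrt\Pi)^2$ is $\Lambda z+\Pi^2/8-\sqrt\Lambda\,\Pi^{3/2}/3$. The resulting integrals over $[0,z_1]$ and $[z_1,\ln2]$ are less than $3.5728$ and $1.3100$. Altogether,
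\[
V>7.4412+0.8116-3.5728-1.3100-0.0021=3.3679 ,
\]
which proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:hard}}\label{app:hard}

Let $\alpha(b)=x(0,b)$. By DSIC, $\alpha$ is nondecreasing and $x(s,b)\le\alpha(b)$. Outside a countable set of $b$, which $B$ avoids almost surely, we have $\alpha(b)=\nu([0,b])$ for a measure $\nu$ of total mass at most one.

By the payment identity~\cite{Mye81} and individual rationality, at the profile $(0,b)$ the seller receives at least $\int_0^1x(s,b)\,ds$ in expectation. The buyer pays at most $b\alpha(b)-\int_0^b\alpha$ in expectation. As there is no deficit,
\begin{equation}\label{eq:budget}
\int_0^1x(s,b)\,ds\ \le\ \int_{[0,b]}p\,d\nu(p).
\end{equation}

For $b\ge0.15$, write $w=w(b)\in(0,1]$ and put $\sigma(b)=0.55-0.4w\in[0,1]$. Then $b-\sigma=(1-w)(0.75-0.4w)/w\ge0$. We have
\[
(b-s)\,x(s,b)\le(b-\sigma)\,x(s,b)+(\sigma-s)^+\alpha(b).
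\]
With~\eqref{eq:budget}, the gain at $b$ is therefore
\[
\frac47\Big(\frac34b\,\alpha(b)+\int_0^1(b-s)\,x(s,b)\,ds\Big)
\le\frac47\int_{[0,b]}\Big(\frac34b+\frac{\sigma^2}2+p(b-\sigma)\Big)d\nu(p).
\]
Since $\E[S]=\frac47\cdot\frac12$, the welfare is at most $\frac47\big(\frac12+\sup_pR(p)\big)$, where
\[
R(p)=\E\Big[\Big(\tfrac34B+\tfrac12\sigma(B)^2+p\big(B-\sigma(B)\big)\Big)\ind[B\ge p]\Big].
\]

The function $R$ is increasing on $[0,0.15]$. For $p\ge0.15$, let $w=w(p)$. The variable $w(B)$ has density $1.2(t+t^2)$ on $(0,1]$, and $B=0.75/w(B)-0.6$. Integration gives
\begin{align*}
\E\big[(B-\sigma(B))\,\ind[B\ge p]\big]&=0.9w-0.24w^2-0.3w^3+0.12w^4,\\
\E\big[\big(\tfrac34B+\tfrac12\sigma(B)^2\big)\ind[B\ge p]\big]&=0.675w+0.15825w^2-0.2075w^3-0.042w^4+0.0192w^5 .
\end{align*}
Substituting $p=0.75/w-0.6$,
\[
10^4R(p)=6750-450w+772.5w^2+625w^3-1140w^4+192w^5 .
\]
With $d=w-0.8$, this is equivalent to
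\[
6803-10^4R(p)=2.62944-44.496\,d+d^2\big(23.084+830.36w+832.8w^2-192w^3\big).
\]
The last factor is positive on $[0,1]$, which settles $d\le0$. For $d\ge0$ that factor exceeds $1000$, and $2.62944-44.496d+1000d^2>0$. So $R\le0.6803$, and the welfare is at most $\frac47\cdot1.1803$.

It remains to compute $\OPT$. Let $K(s)=\E[(B-s)^+]$. Then $K(s)=0.45\,w(s)+0.15\,w(s)^2$ for $s\ge0.15$, and $K(s)=0.75-s$ for $s\le0.15$. Hence
\[
\frac74\,\OPT=\frac12+\frac34K(0)+\int_0^1K(s)\,ds
=1.16375+0.3375\ln\frac{32}{15}+0.1125\cdot\frac{17}{32}>1.4792 .
\]
The ratio is at most $1.1803/1.4792<0.798$. \qed

\section{Proof of Theorem~\ref{thm:markets}}\label{app:markets}

\paragraph{Active edges.} Isolated agents never trade, so we ignore them. Call a set $T$ of agents \emph{tradable} if it is the vertex set of a matching, and fix one such matching $M_T$. The weight of $T$ is the sum of its buyers' reports minus the sum of its sellers' reports. ``Best'' means of maximum weight, with ties broken by a fixed order on sets.

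Let $T_i$ be the best tradable set containing agent $i$. It does not depend on $i$'s report. Call an edge $ij$, with buyer $i$ and seller $j$, \emph{active} if $T_i=T_j$ and $ij\in M_{T_i}$. We need three properties.

(a) The only edge at an agent $i$ that can be active is the one covering $i$ in $M_{T_i}$, and $i$'s report does not affect which edge this is. In particular, the active edges form a matching.

(b) If $T^*$ is the best tradable set, then $T_i=T^*$ for all $i\in T^*$. So every edge of the optimal matching $M_{T^*}$ is active.

(c) Fix all reports except $b_i$ and $s_j$. Either $ij$ is never active, or it is active exactly when $b_i$ lies in an upward half-line with endpoint $L$ and $s_j$ lies in a downward half-line with endpoint $U$. Here $-\infty\le L\le U\le\infty$.

To prove (c), let $T_{ij}$ be the best tradable set containing both agents. It depends on neither report, and $ij$ is active if and only if $ij\in M_{T_{ij}}$ and $T_i=T_j=T_{ij}$. Omit $b_i$ and $s_j$ from all weights. Let $W_{ij}$, $W_i$ and $W_j$ be the largest weights of tradable sets containing both agents, only $i$, and only $j$, respectively, with value $-\infty$ if there is no such set. Then $T_j=T_{ij}$ is a condition on $b_i$ alone, with threshold $L=W_j-W_{ij}$. Likewise, $T_i=T_{ij}$ is a condition on $s_j$ alone, with threshold $U=W_{ij}-W_i$.

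For $L\le U$, take a matching $M$ covering $i$ but not $j$, and a matching $M'$ covering $j$ but not $i$. The path of $M\triangle M'$ that starts at $i$ enters sellers only through edges of $M$, so it avoids $j$. Exchanging $M$ and $M'$ along this path preserves their total weight. It produces one matching that covers both agents and one that covers neither. Adding $ij$ to the second shows that $W_i+W_j\le2W_{ij}$, which is $L\le U$.

\paragraph{The mechanisms.} For each edge $ij$, condition on the other agents' reports and on $ij$ being active. If activity has conditional probability zero, the edge does not trade. Otherwise, by (c), $B_i$ and $S_j$ remain independent. We choose a bilateral mechanism for their conditional distributions. This choice depends on neither $b_i$ nor $s_j$.

For (i), take the allocation rule $x$ of Theorem~\ref{thm:main}, and let $\tilde x=x\cdot\ind[ij\text{ is active}]$. By (c), $\tilde x$ is monotone in each report. We use the expected payments of~\cite{Mye81}: the buyer pays $b_i\tilde x-\int_0^{b_i}\tilde x(s_j,t)\,dt$, and the seller receives $s_j\tilde x+\int_{s_j}^\infty\tilde x(t,b_i)\,dt$. Together with (a), this gives DSIC.

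The same formulas with $x$ in place of $\tilde x$ are the expected payments of the bilateral lottery, which has no deficit. On active profiles, passing to $\tilde x$ only decreases the two integrals, so there is still no deficit. We collect these amounts, divided by $\tilde x$, only when trade occurs. Individual rationality and no deficit then hold in every realization.

For (ii), take an optimal fixed price and move it to the nearest point $p$ of $[L,U]$. This loses no trade on active profiles. Trade at price $p$ if $ij$ is active and $s_j\le p\le b_i$. Since $L\le p\le U$, the price $p$ is the threshold report of both agents. So the mechanism is DSIC by (a), and it is individually rational and strongly budget balanced.

\paragraph{Welfare.} Let $\rho$ be $0.77$ in case (i) and $\beta_*$ in case (ii). The bilateral guarantee says that the expected gain is at least $\rho\,\E[(B-S)^+]-(1-\rho)\E[S]$. We apply it to each conditional instance and sum over edges. The total expected gain is at least
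\[
\rho\,\E\Big[\sum_{ij\text{ active}}(B_i-S_j)^+\Big]-(1-\rho)\,\E\Big[\sum_{ij\text{ active}}S_j\Big].
\]
By (b), the first expectation is at least $\OPT-\sum_j\E[S_j]$. By (a), the second is at most $\sum_j\E[S_j]$. Adding $\sum_j\E[S_j]$ gives welfare at least $\rho\cdot\OPT$. \qed

\end{document}
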